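\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lie}{\mathcal L}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Levi decomposition for Poisson structures of class $C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Poisson structures, normal forms, Levi decomposition, linearization, finite differentiability}
\subjclass{53D17, 58C15, 35K65}

\begin{abstract}
For every integer $k\geq1$, a Poisson structure of class $C^k$ which vanishes at a point has a Levi decomposition of class $C^k$ with respect to any compact semisimple subalgebra of its isotropy algebra. This removes from a theorem of Monnier and Zung both the loss of half of the derivatives and the lower bound on their number. In particular, Conn's linearization theorem holds in every class $C^k$, including $C^1$. The regularity obtained is optimal, and the statement fails for every noncompact semisimple algebra. The main new tool is a degenerate parabolic flow which makes a Poisson structure smooth along its leaves by a $C^k$ change of coordinates.
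\end{abstract}
\maketitle

\section{Introduction}

At a zero of a Poisson structure, the Lie algebra of functions maps onto a finite-dimensional Lie algebra, the isotropy algebra. A Levi decomposition lifts a semisimple subalgebra of the isotropy algebra to the functions, and linearizes its Hamiltonian action. Such decompositions were constructed by Wade \cite{Wade} in the formal category, by Zung \cite{Zung} in the analytic category, and, for compact subalgebras, by Monnier and Zung \cite{MZ} in the differentiable category. Here we determine how many derivatives the last result needs.

Let $\Pi$ be a Poisson structure of class $C^k$, $k\ge1$, near $0\in\R^n$, with $\Pi(0)=0$. The bracket $\{f,g\}=\Pi(df,dg)$ is defined for all $C^1$ functions. The linear part $\Lambda$ of $\Pi$ makes the linear functions into a Lie algebra $\fl$. Let $\fg\subset\fl$ be a semisimple subalgebra and $\fr$ a $\fg$-invariant complement. Choose bases $(x_i)$ of $\fg$ and $(y_j)$ of $\fr$, and write $z=(x,y)$, $[x_i,x_j]=\sum c_{ij}^lx_l$, $[x_i,y_j]=\sum a_{ij}^ly_l$. A \emph{$C^k$ Levi decomposition} of $\Pi$ with respect to $\fg$ is a local system of $C^k$ coordinates $(x',y')=(x,y)+o(|z|)$ such that
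\begin{equation}\label{levi}
\{x'_i,x'_j\}=\sum c_{ij}^lx'_l,\qquad \{x'_i,y'_j\}=\sum a_{ij}^ly'_l .
\end{equation}

Monnier and Zung proved that, for compact $\fg$, a structure of class $C^{2q-1}$ has a $C^q$ Levi decomposition if $l(n)\le q\le\infty$. Their proof takes $l(n)>8(3[n/2]+8)^2$, which means more than $1900$ derivatives in dimension $3$. The case $\fg=\fl$, $q=\infty$ is Conn's theorem \cite{Conn}. Later, Crainic and Fernandes \cite{CF} gave a geometric proof of Conn's theorem, and Miranda, Monnier and Zung \cite{MMZ} proved the rigidity of Hamiltonian actions of compact semisimple algebras. M\u{a}rcu\c{t} \cite{Marcut} obtained a rigidity theorem for smooth structures which contains Conn's theorem and requires smallness in $C^p$, $p=7([n/2]+5)$. As far as we know, the finitely differentiable statement of \cite{MZ} has not been improved, even for $\fg=\fl$.

\begin{thm}\label{main}
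Let $k\geq1$ be an integer, and let $\Pi$ be a $C^k$ Poisson structure near $0\in\R^n$ with $\Pi(0)=0$. Then $\Pi$ has a $C^k$ Levi decomposition with respect to any compact semisimple subalgebra $\fg\subset\fl$. It can be chosen so that the remaining brackets $\{y'_i,y'_j\}$ are also of class $C^k$.
\end{thm}

When $\fg=\fl$, this says that a $C^k$ Poisson structure with a compact semisimple linear part is $C^k$-linearizable. One derivative is used to define the linear part, so the range $k\ge1$ is the whole range.

Theorem \ref{main} rests on the following regularization theorem, which holds at any point and involves no group. For a bivector field $P$ we put $X_i=\{z_i,\cdot\}=\sum_aP^{ia}\partial_a$, and $X_I=X_{i_1}\cdots X_{i_p}$ for a word $I$ of length $|I|=p$. A $C^1$ vector field acts on continuous functions in the sense of distributions.

\begin{thm}\label{reg}
A $C^k$ Poisson structure, $k\ge1$, is locally isomorphic, by a $C^k$ diffeomorphism, to a $C^k$ Poisson structure $P$ such that $X_I\partial^\alpha P^{ij}$ is continuous for every word $I$ and all $|\alpha|\le k$.
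\end{thm}

All iterated $P$-brackets of the coordinates are then of class $C^k$ (Lemma \ref{algebra}). The next result shows that the conclusion of Theorem \ref{main} cannot be strengthened and that its hypothesis on $\fg$ cannot be weakened.

\begin{thm}\label{sharp}
{\rm(a)} For every $k\geq1$ there is a $C^k$ Poisson structure with $\fl=\fg=\mathfrak{so}(3)$ which has no Levi decomposition of class $C^{k,\alpha}$ for any $\alpha>0$.

{\rm(b)} For every noncompact semisimple Lie algebra $\fg$ there is a $C^\infty$ Poisson structure with $\fg\subset\fl$ which has no $C^1$ Levi decomposition with respect to $\fg$.
\end{thm}

Smooth nonlinearizable structures with $\fl=\fg$ of real rank at least $2$ are due to Weinstein \cite{Weinstein}. In (b) one cannot always take $\fl=\fg$, since $\mathfrak{sl}_2(\mathbb C)$ is smoothly nondegenerate by a theorem of M\u{a}rcu\c{t} and Zeiser \cite{MaZe}. Our example adapts the nonlinearizable actions of Guillemin--Sternberg \cite{GS} and Cairns--Ghys \cite{CG}.

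To prove Theorem \ref{reg}, we let the coordinates evolve by $\dot z_i=\sum_l\{z_l,\{z_l,z_i\}\}$. This is the Yang--Mills heat flow of a constant connection with values in the Poisson algebra; the double bracket is familiar from matrix models and from the geometry of surfaces, see \cite{AHH}. We estimate the flow by Bernstein's method, as in the smoothing of metrics by the Ricci flow \cite{BMR,Shi}. Its velocity is $O(t^{-1/2})$ in $C^k$, so it generates a $C^k$ isotopy. We then run a Nash--Moser iteration modelled on those of \cite{Conn,MZ}, with one essential difference: all our operators are built from Hamiltonian flows of $P$ itself. Derivatives are therefore lost only along the leaves, where Theorem \ref{reg} provides infinitely many. In exchange, we have to average over an approximate action instead of the linear one.

Sections \ref{s:smooth} and \ref{s:hom} construct the smoothing and homotopy operators. Section \ref{s:proof} deduces Theorem \ref{main} from Theorem \ref{reg}, which is proved independently in Section \ref{s:reg}. Section \ref{s:sharp} contains the examples.

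\section{Smoothing operators and inequalities along the leaves}\label{s:smooth}

Let $B_r$ be the open ball of radius $r$ about $0$. In this section and the next, $P$ is a $C^k$ Poisson structure on $B_4$ such that every $X_I\partial^\alpha P^{ij}$, $|\alpha|\le k$, is continuous and bounded. Each constant $C$ depends on $P$ only through finitely many of these bounds.

Let $\cE^p$ be the Banach space of functions $g$ on $B_4$ such that $X_Ig$ is continuous and bounded for $|I|\le p$, and let $\cE=\bigcap\cE^p$. We use Friedrichs' lemma \cite{Fr}: if $Y$ is a $C^1$ vector field, $g$ is continuous, and a subscript $\eps$ denotes mollification, then $Y(g_\eps)-(Yg)_\eps\to0$ locally uniformly. Thus $X_ig_\eps\to X_ig$ for $g\in\cE^1$. It follows that the product and chain rules hold in $\cE^p$, which is therefore a Banach algebra.

Let $\cA^p$ be the space of functions $f$ such that $X_If$ is $C^k$ with bounded derivatives for $|I|\le p$. Put
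\[
|f|_p(z)=\max_{|I|\le p,\ |\alpha|\le k}|\partial^\alpha X_If(z)|,\qquad \|f\|_p=\sup_{B_4}|f|_p .
\]
Note that $\|\cdot\|_0$ is already the $C^k$ norm. Let $\cA=\bigcap\cA^p$, and let $\cA_c$ consist of the elements of $\cA$ supported in $\overline B_3$. We write $X_f=\{f,\cdot\}$. The components of $X_f$ are $-X_if$, so $X_f$ is $C^k$ when $f\in\cA^1$.

\begin{lem}\label{algebra}
{\rm(a)} A $C^k$ function $f$ belongs to $\cA^p$ if and only if $\partial^\alpha f\in\cE^p$ for $|\alpha|\le k$. Moreover $|f|_p$ is pointwise comparable to $\max_{|I|\le p,|\alpha|\le k}|X_I\partial^\alpha f|$.

{\rm(b)} $\cA$ is a Poisson algebra containing $C^\infty(\overline B_4)$, and
\begin{equation}\label{bracket}
|\{f,g\}|_p\le C\sum_{a+b=p}|f|_{a+1}|g|_{b+1}.
\end{equation}

{\rm(c)} For $f\in\cA_c$ and $a\le p\le b$ we have $\|f\|_p^{b-a}\le C\|f\|_a^{b-p}\|f\|_b^{p-a}$.
\end{lem}

\begin{proof}
Part (a) follows by induction on $p$ from the identity
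\begin{equation}\label{comm}
\partial^\alpha X_if=X_i\partial^\alpha f+\sum_a\sum_{0<\beta\le\alpha}\binom\alpha\beta\partial^\beta P^{ia}\,\partial_a\partial^{\alpha-\beta}f .
\end{equation}
Indeed, the last sum has coefficients in $\cE$ and contains at most $k$ derivatives of $f$. In particular $P^{ij}\in\cA$, and $\cA$ contains the smooth functions by the chain rule.

Let $f,g$ be smooth and $|\alpha|\le k$. The only terms of $\partial^\alpha\{f,g\}$ which can contain $k+1$ derivatives of $f$ or $g$ are
\[
\{f,\partial^\alpha g\}=\sum\partial_if\,X_i\partial^\alpha g,\qquad \{\partial^\alpha f,g\}=-\sum\partial_ig\,X_i\partial^\alpha f .
\]
Hence $|\{f,g\}|_0\le C|f|_1|g|_1$. For $f\in\cA^1$, Friedrichs' lemma and \eqref{comm} give $|f_\eps-f|_1\to0$ locally uniformly. So the bracket of two elements of $\cA^1$ is $C^k$ and satisfies the same inequality.

The same approximation gives $\Lie_{X_f}P=0$ for $f\in\cA^1$, so the flow $\phi_s$ of $X_f$ preserves $P$. For $g,h\in\cA^1$, the curves $g\circ\phi_s$ and $h\circ\phi_s$ are differentiable in $C^1$, because $X_fg$ and $X_fh$ are $C^1$. Differentiating $\{g,h\}\circ\phi_s=\{g\circ\phi_s,h\circ\phi_s\}$ gives the Jacobi identity. In particular each $X_i$ is a derivation of the bracket, and (b) follows.

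Taylor's formula along the flow of $X_i$ gives $\|X_ig\|_0\le C(s^{-1}\|g\|_0+s\|X_i^2g\|_0)$ for $g\in\cA_c$ and small $s>0$. Taking $g=X_If$ and optimizing in $s$, we get $\|f\|_p^2\le C\|f\|_{p-1}\|f\|_{p+1}$, which implies (c).
\end{proof}

\begin{lem}\label{transport}
Let $h_t=\sum a_l(t)h_l$, $0\le t\le1$, be a finite sum with $h_l\in\cA_c$ and $a_l$ piecewise smooth, and put $\|h\|_p=\sup_t\|h_t\|_p$. For $f\in\cA$, the solution of $\dot f_t=\{h_t,f_t\}$, $f_0=f$, lies in $\cA$, and depends continuously in $\cA$ on $t$ and on the $a_l$. Along each trajectory $z_t$ of $-X_{h_t}$,
\begin{equation}\label{pointwise}
|f_t|_p(z_t)\le C|f|_p(z_0),
\end{equation}
where $C$ depends on a bound for $\|h\|_{p+1}$. If $f\in\cA_c$, then
\begin{equation}\label{tame}
\|f_t\|_p\le C(\|f\|_p+\|h\|_{p+1}\|f\|_1),
\end{equation}
where $C$ depends on $h$ only through a bound for $\|h\|_2$.
\end{lem}

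\begin{proof}
The solution is given by $f_t(z_t)=f(z_0)$. Let $\phi$ be the flow of $-X_{h_t}$ between any two times. It is a $C^k$ Poisson diffeomorphism, so
\begin{equation}\label{chain}
X_i(g\circ\phi)=\sum_j\big((D\phi)^{-1}\big)_{ij}\,(X_jg)\circ\phi
\end{equation}
for smooth $g$, and by approximation for $g\in\cE^1$.

Suppose that for every $g\in\cE^p$ the function $g\circ\phi$ lies in $\cE^p$ and depends continuously on the two times and on the $a_l$. This is true for $p=0$. The entries of $DX_{h_l}$ lie in $\cE$, so the variational equation for $D\phi$ is a linear differential equation over the Banach algebra $\cE^p$. Thus $(D\phi)^{\pm1}$ has entries in $\cE^p$, and \eqref{chain} gives the assertion for $p+1$. The derivatives $\partial^\alpha\phi$, $2\le|\alpha|\le k$, solve inhomogeneous equations of the same kind, so they lie in $\cE$ too. By Lemma \ref{algebra}(a), $f_t\in\cA$, with continuous dependence.

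Now $\partial_tX_If_t-\{h_t,X_If_t\}$ is a sum of terms $\{X_{I'}h_t,X_{I''}f_t\}$ with $|I'|\ge1$ and $|I'|+|I''|=|I|$. The $C^k$ norm of $\phi$ is controlled by $\|h\|_1$. So Duhamel's formula and \eqref{bracket} give
\[
|f_t|_p(z_t)\le C|f|_p(z_0)+C\int_0^t\sum_{a=1}^p\|h\|_{a+1}\,|f_s|_{p+1-a}(z_s)\,ds .
\]
Gronwall's lemma gives \eqref{pointwise}. If $f\in\cA_c$, then by Lemma \ref{algebra}(c) the integrand is at most $C(\|h\|_2\|f_s\|_p+\|h\|_{p+1}\|f_s\|_1)$, and \eqref{tame} follows in the same way.
\end{proof}

Fix a smooth radial function $\theta$ supported in $\overline B_3$ and equal to $1$ on $B_2$. Fix also $\rho\in C_c^\infty(B_1)$ with integral $1$. For $v\in\R^n$, let $\phi_v$ be the time-one Hamiltonian flow of $\theta\sum v_jz_j$. The smoothing operators are
\[
S(t)f=\int\rho(v)\,f\circ\phi_{v/t}\,dv .
\]

\begin{lem}\label{smoothing}
If $f\in\cA$ is supported in $B_1$ and $t$ is larger than a constant, then $S(t)f\in\cA_c$ and
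\[
\|S(t)f\|_p\le C\|f\|_p,\quad \|f-S(t)f\|_p\le Ct^{-1}\|f\|_{p+1},\quad \|S(t)f\|_{p+1}\le Ct\|f\|_p .
\]
\end{lem}

\begin{proof}
For large $t$ the support of $S(t)f$ lies in $B_{3/2}$. The first two inequalities follow from \eqref{pointwise} and from $f\circ\phi_v-f=\sum v_j\int_0^1(X_jf)\circ\phi_{sv}\,ds$.

For $g\in\cA$, Duhamel's formula gives
\[
\partial_{v_j}(g\circ\phi_v)=\{Q_j,g\circ\phi_v\}=\sum_i\partial_iQ_j\,X_i(g\circ\phi_v),\qquad Q_j=\int_0^1(\theta z_j)\circ\phi_{sv}\,ds .
\]
(The $Q_j$ are the functions used by Karasev and Weinstein to construct symplectic realizations.) By induction, $v\mapsto g\circ\phi_v$ is smooth with values in $\cA$. For small $v$ the matrix $DQ$ is close to the identity on $B_{3/2}$. There we can write
\begin{equation}\label{parts}
X_i(g\circ\phi_v)=\sum_jb_{ij}(v)\,\partial_{v_j}(g\circ\phi_v),
\end{equation}
with $b_{ij}$ smooth in $v$, with values in the space $\cE$ of $B_{3/2}$.

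Let $|I|\le p$ and $|\alpha|\le k$. By the chain rule and \eqref{chain}, $X_I\partial^\alpha S(t)f$ is a sum of terms
\[
\int\rho(v)\,b(v/t)\,g\circ\phi_{v/t}\,dv,
\]
where $b$ is of the same type as $b_{ij}$ and $g=X_{I'}\partial^\beta f$ with $|I'|\le p$, $|\beta|\le k$. Apply one more $X_i$ to such a term. If $g$ is smooth, \eqref{parts} and an integration by parts bound the result by $Ct\sup|g|$. By uniform approximation the same holds for continuous $g$. Lemma \ref{algebra}(a) now gives the third inequality.
\end{proof}

\section{Approximate homotopy operators}\label{s:hom}

Let $G$ be the compact simply connected group with Lie algebra $\fg$. Fix a bounded measurable right inverse $\log:G\to\fg$ of the exponential map. Consider a linear map $\mu:\fg\to\cA_c$ and its curvature
\[
F(\xi,\eta)=\{\mu_\xi,\mu_\eta\}-\mu_{[\xi,\eta]} .
\]
Norms of vector-valued functions are taken componentwise. If $E$ is a finite-dimensional $G$-module, define $L_\xi=\xi\otimes1+1\otimes\{\mu_\xi,\cdot\}$ on $E\otimes\cA$. Then
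\begin{equation}\label{curv}
[L_\xi,L_\eta]-L_{[\xi,\eta]}=\{F(\xi,\eta),\cdot\}.
\end{equation}
For a piecewise smooth $a:[0,1]\to\fg$, let $U_a$ be the time-one solution operator of $\dot c=L_{a(t)}c$, given by Lemma \ref{transport}. We write $e^{L_\xi}$ when $a$ is the constant $\xi$. The averaging operator is
\[
A=\int_Ge^{L_{\log g}}\,dg .
\]

Let $\cO_\ell(z)$ be the set of points reached from $z$ in time $1$ along a field $X_{\mu_{a(t)}}$ with $|a|\le\ell$. Put $[c]_{q,\ell}(z)=\sup_{\cO_\ell(z)}|c|_q$. For linear operators depending on $\mu$, we write $R\approx R'$ if for each $p$ there are $q$ and $\ell$, independent of $\mu$, such that
\[
|Rc-R'c|_p\le C\,[F]_{q,\ell}\,[c]_{q,\ell}
\]
pointwise, with $C$ depending on $\mu$ only through a bound for $\|\mu\|_q$. By \eqref{bracket} and \eqref{pointwise}, we have $\{F(\xi,\eta),\cdot\}\approx0$, and the relation $\approx$ is preserved by composition on either side with $L_\xi$, with $U_a$ for bounded $a$, and with constant linear maps.

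\begin{lem}\label{average}
We have $L_\xi A\approx0$. If $E=\R$, there is an $\ell$ such that
\begin{equation}\label{nearinv}
|Af(z')-Af(z)|\le C\,[F]_{0,\ell}(z)\,\|f\|_0\qquad\text{for }z'\in\cO_1(z),
\end{equation}
where $C$ depends on a bound for $\|\mu\|_1$.
\end{lem}

\begin{proof}
Let $\gamma(s,t)$ be a smooth homotopy of paths in $G$ starting at the identity, with fixed end points. Put $a=(\partial_t\gamma)\gamma^{-1}$ and $b=(\partial_s\gamma)\gamma^{-1}$, so that $\partial_sa-\partial_tb=[b,a]$. Let $U(s,t)$ solve $\partial_tU=L_aU$, $U(s,0)=1$. By \eqref{curv}, $Z=\partial_sU-L_bU$ satisfies $\partial_tZ=L_aZ+\{F(a,b),U\,\cdot\}$. Since $b=0$ at $t=0$ and $t=1$,
\begin{equation}\label{hol}
\partial_sU(s,1)c=\int_0^1U(s,1)U(s,t)^{-1}\{F(a,b),U(s,t)c\}\,dt .
\end{equation}

Two smooth paths of bounded speed with the same end points are joined by a homotopy in which $a$ and $b$ are uniformly bounded. Indeed, by Arzel\`a--Ascoli every based loop of bounded speed is uniformly close to one of finitely many smooth loops, and these are contractible. Piecewise smooth paths can be made smooth by reparametrization.

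Let $|a|\le1$, and let $g_a$ be the end point of the corresponding path in $G$. Then \eqref{hol} gives $U_ae^{L_{\log g}}\approx e^{L_{\log(g_ag)}}$, uniformly in $a$ and $g$. Integrating over $G$, we get $U_aA\approx A$. So for $|\xi|\le1$,
\[
L_\xi A\approx\int_0^1L_\xi e^{sL_\xi}A\,ds=e^{L_\xi}A-A\approx0 .
\]
The absolute value of the bracket in \eqref{hol} is controlled by the first derivatives of its two arguments. Since $k\ge1$, this gives \eqref{nearinv}.
\end{proof}

Now take $E=\wedge^\bullet\fg^*$. Let $(e_j)$ and $(e^j)$ be dual bases of $\fg$ and $\fg^*$. Let $\delta_0=\frac12\sum e^j\wedge\ad^*_{e_j}$ be the Chevalley--Eilenberg differential with trivial coefficients, and put
\begin{equation}\label{delta}
\delta=\delta_0+\sum e^j\wedge\{\mu_{e_j},\cdot\}=\sum e^j\wedge L_{e_j}-\delta_0 .
\end{equation}
The usual computations give
\begin{equation}\label{cartan}
\delta\iota_\xi+\iota_\xi\delta=L_\xi,\qquad [L_\xi,\delta]=\sum e^j\wedge\{F(\xi,e_j),\cdot\},\qquad \delta F=0 ,
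\end{equation}
the last equality being the Jacobi identity. The curvature of $\mu+\varphi$ is
\begin{equation}\label{newF}
F(\xi,\eta)+\delta\varphi(\xi,\eta)+\{\varphi_\xi,\varphi_\eta\}.
\end{equation}
By Whitehead's lemma $H^2(\fg,\R)=0$. So there is a $G$-equivariant map $\kappa$ of degree $-1$ on $\wedge^\bullet\fg^*$ with $\delta_0\kappa+\kappa\delta_0=1$ on $\wedge^2\fg^*$. Define
\[
H=\kappa A+H_0,\qquad H_0=\int_G\int_0^1e^{sL_{\log g}}\,\iota_{\log g}\,ds\,dg .
\]

\begin{lem}\label{homotopy}
There are integers $q\ge3$ and $\ell$ such that
\[
|F+\delta HF|_0\le C[F]_{q,\ell}^2,\qquad |HF|_0\le C[F]_{0,\ell},\qquad \|F\|_p+\|HF\|_p\le C_p\|\mu\|_{p+1}
\]
for all $p$. The constants depend on $\mu$ only through a bound for $\|\mu\|_q$.
\end{lem}

\begin{proof}
We also use $\approx$ for the results of applying equivalent operators to $F$. By \eqref{cartan} and Duhamel's formula, $\delta e^{sL_\xi}\approx e^{sL_\xi}\delta$. Hence $\delta AF\approx0$, and
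\[
AF-F=\int_G\int_0^1e^{sL_{\log g}}\,\delta\iota_{\log g}F\,ds\,dg\approx\delta H_0F .
\]
By Lemma \ref{average}, $L_\xi AF\approx0$ and $L_\xi\kappa AF=\kappa L_\xi AF\approx0$. So \eqref{delta} gives first $\delta_0AF\approx0$, and then
\[
\delta\kappa AF\approx-\delta_0\kappa AF\approx-AF .
\]
Therefore $F+\delta HF\approx0$, which is the first inequality. The second follows from \eqref{pointwise}. The third follows from \eqref{bracket}, Lemma \ref{algebra}(c) and \eqref{tame}.
\end{proof}

We enlarge $q$ and $\ell$ so that \eqref{nearinv} holds with this $\ell$, and so that for $E=\fr^*$ and $|\xi|\le1$,
\begin{equation}\label{equiv}
|L_\xi Ac|_0\le C[F]_{q,\ell}\|c\|_q .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{s:proof}

Choose a Euclidean norm on $\R^n=\fl^*$ which is invariant under $G$. Replace $\Pi$ by the structure $P$ of Theorem \ref{reg}. After an affine change of coordinates the isomorphism is $z+o(|z|)$, so $P(0)=0$ and $P$ has linear part $\Lambda$.

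As in \cite{Conn,MZ}, it is enough to treat $P_\lambda(z)=\lambda^{-1}P(\lambda z)$ for one small $\lambda>0$. As $\lambda\to0$, $P_\lambda\to\Lambda$ in $C^k(\overline B_4)$. For $P_\lambda$, the functions $X_I\partial^\alpha P^{ij}$ become $\lambda^{|\alpha|-1}(X_I\partial^\alpha P^{ij})(\lambda z)$. These stay bounded; for $\alpha=0$ this is because $X_IP^{ij}$ is $C^1$ and vanishes at $0$. Hence the constants of Sections \ref{s:smooth} and \ref{s:hom} are independent of $\lambda$. From now on all brackets are those of $P_\lambda$.

We construct maps $\mu^d:\fg\to\cA_c$, starting from $\mu^0_\xi=\theta\xi$, where $\xi\in\fg$ is viewed as a linear function. The objects attached to $\mu^d$ carry the index $d$. Put
\[
N=40q,\qquad t_{d+1}=t_d^{3/2},\qquad r_d=\tfrac14(1+2^{-d}),\qquad s_d=\tfrac14(r_d-r_{d+1}),
\]
where $t_0$ is large. Round balls are not invariant enough for our purpose, so we use the sublevel sets of $R_d=A_d(|z|^2)$:
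\[
\Omega_d^i=\{R_d<r_d-is_d\},\qquad i=0,1,2,3 .
\]
Below, $M_d$ stands for a quantity of the form $C^{d+1}$, with $C$ independent of $d$, $t_0$ and $\lambda$. For any $\beta>0$, we have $M_d\le t_d^\beta$ for all $d$ once $t_0$ is large.

As long as $\|\mu^d\|_q$ stays bounded, the functions $R_d$ are uniformly Lipschitz. We can then choose smooth cut-off functions $\psi_d$, supported in $\Omega_d^0$ and equal to $1$ on $\Omega_d^1$, and $\chi_d$, supported in $\Omega_d^2$ and equal to $1$ on $\Omega_d^3$, with $\|\psi_d\|_N,\|\chi_d\|_N\le M_d$. The iteration is
\[
\varphi^d=\chi_dH_dF^d,\qquad \mu^{d+1}=\mu^d+S(t_d)\varphi^d .
\]

\begin{lem}\label{iteration}
If $t_0$ is large enough, and then $\lambda$ is small enough, the following hold for all $d\geq 0$:
\begin{itemize}
\item[$(1_d)$] $\|\mu^{i+1}-\mu^i\|_q\le t_i^{-4/5}$ for $i<d$;
\item[$(2_d)$] $\|\mu^d\|_{N+1}\le t_d^3$;
\item[$(3_d)$] $|F^d|_0\le t_d^{-1}$ on $\Omega_d^0$;
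\item[$(4_d)$] $|R_d(z')-R_d(z)|\le t_d^{-1/2}$ for $z\in\Omega_d^0$ and $z'\in\cO^d_1(z)$.
\end{itemize}
Moreover $[F^d]_{q,\ell}\to0$ uniformly on $B_{1/3}$.
\end{lem}

\begin{proof}
As $\lambda\to0$, $F^0\to0$ in $C^k(B_2)$. Also $\{\mu^0_\xi,|z|^2\}=\theta\{\xi,|z|^2\}\to0$ uniformly, because $\theta$ is radial and the norm is invariant. So $R_0\to|z|^2$ uniformly, and the case $d=0$ follows.

Assume $(1_d)$--$(4_d)$. By $(1_d)$ we have $\|\mu^d-\mu^0\|_q\le1$. By Gronwall's lemma, corresponding trajectories of $\mu^i$ and $\mu^{i+1}$ of bounded length differ by $O(t_i^{-4/5})$, and so do $R_i$ and $R_{i+1}$. Hence we may assume $|R_d-|z|^2|\le1/8$, which gives
\[
B_{1/3}\subset\Omega_d^3\subset\Omega_d^0\subset B_1 .
\]
We may also assume $\ell t_d^{-1/2}\le s_d$. Applying $(4_d)$ $\ell$ times, we get
\begin{equation}\label{stay}
\cO^d_\ell(z)\subset\Omega_d^1\qquad\text{for }z\in\Omega_d^2 .
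\end{equation}

By \eqref{stay}, $(2_d)$, $(3_d)$ and Lemma \ref{homotopy}, both $\psi_dF^d$ and $\varphi^d$ have norm at most $M_dt_d^{-1}$ in $\cA^0$ and at most $M_dt_d^3$ in $\cA^N$. Since $4q/N=1/10$, interpolation gives
\begin{equation}\label{middle}
\|\varphi^d\|_q\le M_dt_d^{-9/10},\qquad [F^d]_{q,\ell}\le M_dt_d^{-9/10}\ \text{ on }\Omega_d^2 .
\end{equation}
With Lemma \ref{smoothing}, this proves $(1_{d+1})$. The same lemma gives $\|\mu^{d+1}\|_{N+1}\le M_dt_d^4\le t_d^{9/2}$, which is $(2_{d+1})$.

We now have $|R_{d+1}-R_d|\le Ct_d^{-4/5}\le s_d$, so $\Omega_{d+1}^0\subset\Omega_d^3$. On this set $\chi_d=1$, and \eqref{newF} reads
\[
F^{d+1}=(F^d+\delta H_dF^d)-\delta\big(\varphi^d-S(t_d)\varphi^d\big)+\{S(t_d)\varphi^d,S(t_d)\varphi^d\},
\]
where $\delta$ is the operator attached to $\mu^d$. By \eqref{middle}, \eqref{bracket} and Lemmas \ref{smoothing} and \ref{homotopy}, the three terms are bounded in $|\cdot|_0$ by $M_dt_d^{-9/5}$, $M_dt_d^{-19/10}$ and $M_dt_d^{-9/5}$. This proves $(3_{d+1})$.

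Finally, let $z\in\Omega^0_{d+1}$. By \eqref{nearinv}, \eqref{stay} and $(3_d)$, $R_d$ varies by at most $Ct_d^{-1}$ on $\cO_1^d(z)$. Passing from $d$ to $d+1$ changes the function and the trajectories by $O(t_d^{-4/5})$. So $R_{d+1}$ varies by at most $Ct_d^{-4/5}\le t_d^{-3/4}$ on $\cO_1^{d+1}(z)$, which is $(4_{d+1})$. The last assertion follows from \eqref{middle}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
By Lemma \ref{iteration}, $\mu^d$ converges in $\cA^q$ to a map $\mu$ whose curvature vanishes on $B_{1/3}$. Define $Y\in\fr^*\otimes\cA_c$ by $Y_u=\theta u$ for $u\in\fr$, and put $Y^d=A_dY$. Since $q\ge3$, Duhamel's formula, \eqref{bracket} and \eqref{pointwise} give
\[
\|Y^{d+1}-Y^d\|_1\le C\|\mu^{d+1}-\mu^d\|_2 .
\]
So $Y^d$ converges in $\cA^1$ to some $Y^\infty$. By \eqref{equiv}, $\{\mu_\xi,Y^\infty_u\}=Y^\infty_{[\xi,u]}$ on $B_{1/3}$. Thus $x_i'=\mu_{x_i}$ and $y_j'=Y^\infty_{y_j}$ satisfy \eqref{levi}. They lie in $\cA^1$, so they and their brackets are of class $C^k$.

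It remains to check their $1$-jets at $0$. Since $P_\lambda(0)=0$, every bracket vanishes at $0$ and $d\{f,g\}(0)=[df(0),dg(0)]$. Suppose that $\mu^d$ has the same $1$-jet as $\mu^0$. Then $F^d$ and $L_\xi Y$ have zero $1$-jet. This property is preserved by Hamiltonian flows, which fix $0$, and by multiplication by cut-off functions. Hence $\mu^{d+1}-\mu^d$ has zero $1$-jet, and so does
\[
Y^d-Y=\int_G\int_0^1e^{sL_{\log g}}L_{\log g}Y\,ds\,dg .
\]
By induction and passage to the limit, $(x',y')=(x,y)+o(|z|)$.
\end{proof}

\section{Proof of the regularization theorem}\label{s:reg}

Using a cut-off function, regard $\Pi$ as a $C^k$ bivector field on the torus $\mathbb T^n=(\R/2\pi\mathbb Z)^n$ which is Poisson on a ball $B$ about the given point $0$. Choose $\chi,\psi\in C_c^\infty(B)$ with $\chi=1$ near $0$ and $\psi=1$ near the support of $\chi$. Mollification destroys the Jacobi identity, so we have to define the flow for arbitrary bivector fields.

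Repeated indices are summed, and $U*V$ denotes a linear combination, with constant coefficients, of products of components of $U$ and $V$. For a smooth bivector field $P$, let $J(f,g,h)=\oint\{f,\{g,h\}\}$ be its Jacobiator, where $\oint$ is the cyclic sum. It is a trivector field, and
\begin{gather}
X_l\{f,g\}=\{X_lf,g\}+\{f,X_lg\}+J(z_l,f,g),\label{j1}\\
[X_i,X_l]=\partial_aP^{il}X_a+J^{ila}\partial_a,\qquad \oint_{ijm}X_iJ^{ljm}=X_lJ^{ijm}+\partial P*J .\label{j2}
\end{gather}
The last equality is the identity $[P,[P,P]]=0$ for the Schouten bracket. Put
\[
w^i=X_lP^{li},\qquad W=\chi^2w^i\partial_i,\qquad T^{ij}=X_lJ^{lij}+J(z_l,P^{li},z_j)+J(z_l,z_i,P^{lj}).
\]
For small $\eps>0$ we consider the equation
\begin{equation}\label{flow}
\partial_tP+\Lie_WP=\chi^2T+\eps^2\partial_a\partial_aP,\qquad P|_{t=0}=\Pi_\eps ,
\end{equation}
where $\Pi_\eps$ is the mollification of $\Pi$ at scale $\eps$. Applying \eqref{j1} twice to $P^{ij}=\{z_i,z_j\}$ gives
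\[
X_lX_lP^{ij}=\{w^i,z_j\}+\{z_i,w^j\}+2\{P^{li},P^{lj}\}+T^{ij}.
\]
Also $X_lX_l=P^{la}P^{lb}\partial_a\partial_b+w^a\partial_a$. Hence \eqref{flow} is the system
\begin{multline}\label{flow2}
\partial_tP^{ij}-(\chi^2P^{la}P^{lb}\partial_a\partial_b+\eps^2\partial_a\partial_a)P^{ij}\\
=-2\chi^2P^{ab}\partial_aP^{li}\partial_bP^{lj}+2\chi\,(w^jX_i\chi-w^iX_j\chi).
\end{multline}
This is a strictly parabolic quasilinear system with scalar principal part. It has a smooth solution for a short time, and the solution can be continued as long as all its space derivatives stay bounded \cite[Chapter 15]{Taylor}.

Introduce the $2n$ vector fields
\[
(\nabla_1,\dots,\nabla_{2n})=(\chi X_1,\dots,\chi X_n,\eps\partial_1,\dots,\eps\partial_n)
\]
and the operators $D_t=\partial_t+W$ and $\Box=D_t-\sum_{\nu=1}^{2n}\nabla_\nu^2$. Explicitly,
\begin{equation}\label{box}
\Box=\partial_t-\chi^2P^{la}P^{lb}\partial_a\partial_b-\eps^2\partial_a\partial_a-(X_l\chi)\,\chi X_l .
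\end{equation}
The quantities to be estimated are
\[
\Gamma_0=(\partial^\alpha P)_{|\alpha|\le k},\qquad K=\eps^{-1}\psi J,\qquad \Gamma=(\Gamma_0,K).
\]
The letter $\sfa$ will denote any polynomial in $\eps$ and $\Gamma$ whose coefficients are fixed smooth functions on $\mathbb T^n$. The letter $\sfb$ will denote any sum of terms $\sfa\,\nabla\Gamma$ and $\sfa$. Thus $\nabla\sfa=\sfb$ and $\sfa\sfb=\sfb$.

\begin{lem}\label{structure}
For $|\alpha|\le k$ we have
\[
\partial^\alpha W=\sfb,\quad \partial_tP+\Lie_WP=\eps\sfb,\quad [\nabla,\nabla]=\sfa\nabla,\quad [D_t,\nabla]=\sfb\nabla,\quad \Box\Gamma=\sfb .
\]
The expressions for $\partial^\alpha W$ and $\Box\Gamma_0$ do not involve $K$.
\end{lem}

\begin{proof}
The only term of $\partial^\alpha W^i$ which can contain $k+1$ derivatives of $P$ is $\chi\nabla_l\partial^\alpha P^{li}$. This gives the first identity. Near the support of $\chi$ we have $J=\eps K$, so $\chi^2T=\eps\sfb$. Also $\eps^2\partial_a\partial_aP=\eps\nabla_{n+a}\partial_aP$. This gives the second identity. The third follows from \eqref{j2}, from $\chi^2J^{ila}\partial_a=\chi^2K^{ila}\nabla_{n+a}$, and from $[\eps\partial_a,\chi X_l]=\partial_a(\chi P^{lb})\nabla_{n+b}$. The fourth follows from the first two, because $[D_t,\eps\partial_a]=-\partial_aW^b\,\nabla_{n+b}$ and
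\[
[D_t,\chi X_i]=\chi(\partial_tP+\Lie_WP)^{ia}\partial_a+\partial_aW^i\,\chi X_a+(\chi w^a\partial_a\chi)\,\chi X_i .
\]

Next, apply $\partial^\alpha$ to \eqref{flow2}. Apart from the principal part applied to $\partial^\alpha P$, the terms which can contain more than $k$ derivatives of $P$ have the forms
\[
\partial_c(\chi P^{la})\,\chi P^{lb}\partial_b(\partial_a\partial^\beta P),\qquad \chi^2P^{ab}\,\partial_aP\,\partial_b\partial^\alpha P,\qquad (X_i\chi)\,\chi X_l\partial^\alpha P,
\]
with $|\beta|=|\alpha|-1$. Each is of type $\sfa\nabla\Gamma_0$. By \eqref{box}, $\Box\Gamma_0=\sfb$.

It remains to treat $K$. The derivative of $J$ with respect to $P$ in the direction of a bivector field $V$ is
\[
(d_PV)^{ijm}=\oint X_iV^{jm}+\partial P*V .
\]
By naturality $d_P\Lie_WP=\Lie_WJ=W(J)+\partial W*J$. Since $J=P*\partial P$, we have $d_P(\partial_a\partial_aP)=\partial_a\partial_aJ+\partial P*\partial^2P$. The leading term of $d_PT$ is $\oint X_iX_lJ^{ljm}$. Commuting $X_i$ with $X_l$ and using both parts of \eqref{j2}, we find
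\[
d_PT=X_lX_lJ+\partial P*XJ+(X\partial P+\partial P*\partial P+\partial J)*J .
\]
Here $\partial J$ is itself a combination of $X\partial P$ and $\partial P*\partial P$, because $J^{ijm}=\oint X_iP^{jm}$. Finally, $d_P(\chi^2T)=\chi^2d_PT+\chi\,X\chi*T$. Applying $d_P$ to \eqref{flow} therefore gives
\[
\Box J=\sfa\nabla J+\sfb J+\eps\sfb .
\]
Multiply this by $\eps^{-1}\psi$. We have $W\psi=0$ and $\chi X_l\psi=0$, so each derivative which falls on $\psi$ brings a factor $\eps$. Since $J=\sfa$ and $\nabla J=\sfb$, we get $\Box K=\sfa\nabla K+\sfb K+\sfb=\sfb$.
\end{proof}

\begin{lem}\label{bernstein}
There is a $t_*>0$ such that, for all small $\eps$, the solution exists on $[0,t_*]$ and
\[
|\Gamma|\le C,\qquad|\nabla\Gamma|\le Ct^{-1/2},\qquad|\nabla^p\Gamma|\le C_{p,\tau}\ \text{ for }t\ge\tau>0 .
\]
The time $t_*$ and the constants are independent of $\eps$.
\end{lem}

\begin{proof}
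On the support of $\psi$, the Jacobi identity for $\Pi$ shows that the Jacobiator of $\Pi_\eps$ is a sum of terms $f_\eps g_\eps-(fg)_\eps$, where $f$ is a component of $\Pi$ and $g$ is a component of $\partial\Pi$. As $f$ is Lipschitz and $g$ is bounded, these terms are $O(\eps)$. So $|\Gamma|\le M$ at $t=0$, with $M$ independent of $\eps$.

Put $Z_p=\nabla^p\Gamma$. Lemma \ref{structure} gives $[\Box,\nabla]=\sfa\nabla^2+\sfb\nabla$. By induction, $\Box Z_p$ is a sum of terms $\sfa\,Z_{p_1}*\dots*Z_{p_m}$ with $m\ge0$, $p_i\ge1$ and $\sum p_i\le p+1$. We combine this with
\[
\Box|Z_p|^2=2\langle Z_p,\Box Z_p\rangle-2|Z_{p+1}|^2
\]
and with the maximum principle, on the interval where the solution exists.

As long as $|\Gamma|\le M+1$, we have
\[
\Box|\Gamma|^2\le-|Z_1|^2+C,\qquad \Box|Z_1|^2\le-|Z_2|^2+C(1+|Z_1|^3).
\]
So for $t\le1$ the function $\Phi=t|Z_1|^2+2|\Gamma|^2$ satisfies $\Box\Phi\le(Ct|Z_1|-1)|Z_1|^2+3C$. As long as $\Phi\le2M^2+1$, we have $|\Gamma|\le M+1$ and $t|Z_1|\le(t(2M^2+1))^{1/2}$. If $t\le t_*$ and $t_*$ is small, it follows that $\Box\Phi\le3C$, whence $\Phi\le2M^2+3Ct_*<2M^2+1$. By continuity this bound persists, which proves the first two estimates.

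Let $p\ge2$, and suppose that $Z_0,\dots,Z_{p-1}$ are bounded for $t\ge\tau/2$. For these times,
\[
\Box|Z_{p-1}|^2\le-|Z_p|^2+C,\qquad\Box|Z_p|^2\le C(1+|Z_p|^2).
\]
For a large constant $C'$, the function $(t-\tau/2)|Z_p|^2+C'|Z_{p-1}|^2$ has $\Box$ bounded above. This bounds $Z_p$ for $t\ge\tau$.

For fixed $\eps$ these estimates control all space derivatives of $P$, since the fields $\eps\partial_a$ are among the $\nabla_\nu$. So the solution extends to $[0,t_*]$.
\end{proof}

\begin{lem}\label{equi}
For each $p\geq0$ and $\tau>0$, the functions $\nabla^p\Gamma_0(t,\cdot)$ are equicontinuous, uniformly in $\eps$ and in $t\in[\tau,t_*]$.
\end{lem}

\begin{proof}
We double the variables. Let $W$ and the $\nabla_\nu$ act diagonally on $\mathbb T^n\times\mathbb T^n$, and define $\Box=\partial_t+W-\sum\nabla_\nu^2$ there. This operator still satisfies the weak maximum principle. With $e(z)=(\cos z_i,\sin z_i)_i$, put
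\[
V=\Gamma_0(z)-\Gamma_0(z'),\qquad\sigma=|e(z)-e(z')|^2 .
\]
By \eqref{box}, $\Box e$ and $\nabla e$ involve $P$ but none of its derivatives, so they are uniformly Lipschitz. Hence $|\Box\sigma|\le C\sigma$. Lemmas \ref{structure} and \ref{bernstein} give $|\Box V|\le C|\nabla V|+Ct^{-1/2}(|V|+\sigma^{1/2})$, and therefore
\[
\Box(|V|^2+\sigma)\le Ct^{-1/2}(|V|^2+\sigma).
\]

Let $\eta>0$. Since $\Pi$ is $C^k$, there is an $M_\eta$, independent of $\eps$, with $|V|^2+\sigma\le\eta+M_\eta\sigma$ at $t=0$. Compare the subsolution $\exp(-2C\sqrt t)(|V|^2+\sigma)$ with the supersolution $\exp(Ct)(\eta+M_\eta\sigma)$. This gives $|V|^2\le C'(\eta+M_\eta\sigma)$ on $[0,t_*]$, which is the case $p=0$.

The flows $\phi^\nu_s$ of the $\nabla_\nu$ at a fixed time $t$ are uniformly Lipschitz for $|s|\le1$. If $f$ is a component of $\nabla^p\Gamma_0$, then $\nabla_\nu f=s^{-1}(f\circ\phi^\nu_s-f)+O(s)$, uniformly for $t\ge\tau$, by Lemma \ref{bernstein}. The lemma follows by induction on $p$.
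\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Let $u_t$ be the flow of the time-dependent field $W$. By the three lemmas, $\|W(t)\|_{C^k}\le Ct^{-1/2}$, and the $k$-th derivatives of $W(t)$ are equicontinuous in space, uniformly in $\eps$, for each $t>0$. Since $t^{-1/2}$ is integrable, the variational equations and Gronwall's lemma show that $u_t$ and its inverse are bounded in $C^k$. With dominated convergence, they also show that the $k$-th derivatives of $u_{t_*}$ are equicontinuous. Moreover,
\[
\frac d{dt}\,u_t^*P(t)=u_t^*(\partial_tP+\Lie_WP)=O(\eps t^{-1/2}),
\]
so $u_{t_*}^*P(t_*)=\Pi_\eps+O(\eps)$ uniformly.

By Arzel\`a--Ascoli, along a sequence $\eps\to0$ the maps $u_{t_*}$ converge in $C^k$ to a diffeomorphism $u$, the fields $P(t_*)$ converge in $C^k$ to a field $P$, and each $\nabla^p\Gamma_0(t_*)$ converges uniformly. Then $u^*P=\Pi$. If $t_*$ is small, $\chi=1$ near $u(0)$, because $W$ is bounded. There $J=\eps K\to0$, so $P$ is Poisson. There also $\nabla_i=X_i$ for $i\le n$, and these fields converge in $C^1$. Hence the uniform limits of the functions $X_I\partial^\alpha P^{ij}(t_*)$ are the corresponding derivatives of $P$, which are therefore continuous.
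\end{proof}

\section{Optimality and the case of noncompact algebras}\label{s:sharp}

\begin{proof}[Proof of Theorem \ref{sharp}{\rm(a)}]
Let $\Lambda$ be the standard linear structure on $\mathfrak{so}(3)^*=\R^3$. Let $f$ be a $C^k$ function with $f(0)=1$ whose $k$-th derivative is not H\"older continuous on any interval. Since $|z|^2$ is a Casimir function, $\Pi=f(|z|^2)\Lambda$ is a $C^k$ Poisson structure.

Let $\Psi$ be a local $C^1$ Poisson diffeomorphism from $\Pi$ to $\Lambda$ fixing $0$. Then $|\Psi|^2$ is a Casimir function of $\Pi$, so $\Psi$ maps each small sphere about $0$ symplectically onto a sphere. The sphere of radius $r$ has symplectic area $4\pi r$ for $\Lambda$ and $4\pi r/f(r^2)$ for $\Pi$. Hence $f(r^2)=r/|\Psi(r,0,0)|$ for small $r>0$, and $\Psi$ cannot be of class $C^{k,\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}{\rm(b)}]
Let $m_0=\dim\fg-\operatorname{rank}\fg$ be the largest dimension of an adjoint orbit. The Killing form takes a positive value, so some $\ad_v$ has an eigenvalue off the imaginary axis. Hence there is a $v_0\in\fg$, with an orbit of dimension $m_0$, such that $\ad_{v_0}$ has an eigenvalue of real part $>1$ and none of real part $1$. Let $\omega(v)\ge0$ be a smooth function of the characteristic polynomial of $\ad_v$, positive at $v_0$ and supported where these two spectral conditions hold. On its support, the sum $E(v)$ of the generalized eigenspaces of $\ad_v$ with real part $>1$ depends smoothly and equivariantly on $v$.

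Fix a Euclidean norm on $\fg$. For $g$ in the adjoint group, let $c(g,v)$ be $\omega(v)$ times the logarithm of the volume dilation of $g:E(v)\to E(gv)$. Then $c(gh,v)=c(g,hv)+c(h,v)$. So $\beta_\xi(v)=\frac d{ds}c(\exp s\xi,v)|_{s=0}$ is a smooth Lie algebra cocycle. It vanishes near $v=0$, and
\[
\beta_v(v)=\omega(v)\operatorname{tr}(\ad_v|_{E(v)})\ge0,
\]
with strict inequality at $v_0$. For $\eps_j>0$ decreasing fast enough, $b_\xi(v)=\sum_{j\ge0}\eps_j\beta_\xi(2^jv)$ is a smooth cocycle which is flat at $0$. Thus the vector fields
\[
Z_\xi(v,s)=-\big([\xi,v],\,b_\xi(v)\big)
\]
define an action of $\fg$ on $V=\fg\times\R$. The orbits of its linear part have dimension at most $m_0$. At the points $(2^{-j}v_0,0)$, the field $Z_{v_0}$ is a nonzero multiple of $\partial_s$, so the $Z_\xi$ span a space of dimension $m_0+1$.

Define a Poisson structure on $\fg^*\times V$ by $\{\xi,\eta\}=[\xi,\eta]$, $\{\xi,f\}=Z_\xi f$ and $\{f,f'\}=0$, for $\xi,\eta\in\fg$ and $f,f'\in C^\infty(V)$. Its isotropy algebra at $0$ is $\fg\ltimes V^*$. Suppose that $(x',y')$ is a $C^1$ Levi decomposition. Near $0$, the set $\Sigma=\{x'=0\}$ is a graph over a neighborhood of $0$ in $V$. By \eqref{levi}, at each point of $\Sigma$ the vectors $X_{x_i'}$ span a space of dimension at most $m_0$. But their projections to $V$ are $\sum_l(\partial x'_i/\partial x_l)Z_{x_l}$, and the matrix $\partial x'/\partial x$ is invertible near $0$. Above $(2^{-j}v_0,0)$, for large $j$, these projections span a space of dimension $m_0+1$. This is a contradiction.
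\end{proof}

\end{document}
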